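# Arrays of vortex spikes and asymmetric solitary water waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fan, Wang and Zheng constructed stationary capillary–gravity waves carrying one vertical column of vortex spikes. We construct finite-energy waves carrying any number of columns, which may contain different numbers of spikes. The threshold for the concentration parameter does not depend on the number of columns. Hence one fixed equation has exponentially many solitary waves with $N$ spikes, and for every $N\ge4$ it has one whose surface has no axis of symmetry. The columns are held together by capillary attraction between the dimples they make in the surface. We also find the exact asymptotics of the gaps and of the surface.

## 1. Introduction and results

Fix $g,\alpha>0$. We study stationary waves with stream function $\Psi$ in the domain $\Omega=\{-1<Y<1+\zeta(X)\}$:

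$$
\begin{cases}
\delta^2\Delta\Psi=\gamma(\Psi)\ \text{ in }\Omega,\qquad \Psi=0\ \text{ on }\partial\Omega,\\[1mm]
\tfrac12|\nabla\Psi|^2+g\zeta-\alpha^2\zeta''(1+\zeta'^2)^{-3/2}=0\ \text{ on }Y=1+\zeta(X).
\end{cases}\tag{1}
$$

We make two assumptions.

**(H1)** The function $\gamma\in C^{1,\sigma}_{\rm loc}(\mathbb R)$, $0<\sigma\le1$, is odd with $\gamma'(0)=1$. The equation $\Delta U=\gamma(U)$ in $\mathbb R^2$ has a positive radial solution $U$ tending to $0$ at infinity.

**(H2)** The kernel of $-\Delta+\gamma'(U)$ in $H^2(\mathbb R^2)$ is spanned by $\partial_1U$ and $\partial_2U$.

These hold for $\gamma(t)=t-|t|^pt$ with any $p>0$ [10]. We write $\lambda=\lim_{r\to\infty}r^{1/2}e^rU(r)>0$; see Lemma 1.

### Known results

Ehrnström, Walsh and Zeng [2] solved (1) with one spike, for small $\delta$.

The best previous result is due to Fan, Wang and Zheng [1]. They assume in addition that $\gamma\in C^4$ and $\gamma''<0$ on $(0,\infty)$. For fixed $n$ and $\delta<\delta_0(n)$, they obtain $n$ spikes of alternating sign on one vertical line, at heights $-1+(2j-1)/n+O(\delta)$. They bound the remainder and $\zeta$ by $e^{-2/(n\delta)}$ up to powers of $\delta$, and they mention more general arrangements as a possible extension. All solutions in [1, 2] are even in $X$.

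There are related results for other kinds of flow. Varholm [4] constructed solitary waves with point vortices on a vertical line. Buffoni, Groves and Toland [5] found infinitely many multi-troughed irrotational traveling waves. Wang, Yan and Zhou [3] constructed asymmetric periodic waves with compactly supported vortex cores, and they discuss the solitary case in an appendix. They point out the difficulty of locating several spikes for the vorticity law in (1), and they work with a different law.

To my knowledge, no localized solution of (1) was known that has spikes on more than one vertical line or that lacks reflection symmetry.

### New results

Call a word $\nu=(\nu_1,\dots,\nu_m)$ of odd positive integers **admissible** if

$$
\frac1{\nu_k}<\frac1{\nu_i}+\frac1{\nu_j}\qquad\text{whenever } i<k<j .
$$

Every monotone or unimodal word is admissible. So is every word with $\max\nu_k<2\min\nu_k$, for instance every word in the letters $3$ and $5$.

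Given an integer $q\ge1$, column $k$ will contain $n_k=q\nu_k$ spikes. Put

$$
Y_{k,j}=-1+\frac{2j-1}{n_k},\qquad s_{k,j}=(-1)^{j-(\nu_k+1)/2},\qquad L_k=\min_{i\le k<j}\Big(\frac2{n_i}+\frac2{n_j}\Big).
$$

**Theorem 1.** Assume (H1) and (H2), and let $M\ge1$. There are $\delta_0,c_0,c,C>0$, depending only on $\gamma,U,g,\alpha,M$, with the following property. Let

$$0<\delta<\delta_0,\qquad 1\le q\le \frac{c_0}{\delta|\log\delta|},$$

and let $\nu$ be an admissible word **of any length** $m$ with entries at most $M$. Then (1) has a classical solution with these properties.

(i) $\Psi,\nabla\Psi,\zeta,\zeta'$ decay exponentially as $|X|\to\infty$, and $\zeta<0$ everywhere.

(ii) There are $0=X_1<\dots<X_m$ such that, in $\Omega$,

$$
\Psi=\sum_{k=1}^m\sum_{j=1}^{n_k}s_{k,j}\,U\Big(\frac{X-X_k}\delta,\frac{Y-Y_{k,j}}\delta\Big)+\mathcal R,\qquad |\mathcal R|+\delta|\nabla \mathcal R|\le e^{-c/(q\delta)} .
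$$

(iii) $L_k-C\delta|\log\delta|\le X_{k+1}-X_k\le 2/n_k+2/n_{k+1}+C\delta|\log\delta|$ for $1\le k<m$.

(iv) If $\nu$ is not a palindrome, the free surface has no vertical axis of symmetry.

**Theorem 2.** Fix $q$ and $\nu$, and let $\delta\to0$. The solutions constructed in Theorem 1 satisfy, uniformly in $X\in\mathbb R$,

$$
\zeta(X)=-(1+o(1))\frac{\lambda^2}{\alpha\sqrt g}\sum_{k=1}^m\sqrt{\frac{\pi n_k}{\delta}}\;e^{-2/(n_k\delta)}\,e^{-\sqrt g\,|X-X_k|/\alpha}.
$$

Moreover,

$$
X_{k+1}-X_k=L_k+\tfrac12\delta\log\delta-\delta\log B_k+o(\delta),
$$

where

$$
B_k=\frac{\lambda^2\sqrt{\pi L_k/2}}{\alpha^2\gcd(n_k,n_{k+1})}\sum_{\substack{i\le k<j\\ 2/n_i+2/n_j=L_k}}\sqrt{n_in_j}\;e^{-\sqrt g\,(L_i+\dots+L_{j-1})/\alpha}.
$$

**Corollary 3.** For each fixed, sufficiently small $\delta$, problem (1) has all of the following solutions.

(a) For every $m\ge1$, a solitary wave with $\Psi>0$ and $m$ spikes in a horizontal row. For this part, oddness of $\gamma$ may be replaced by $\gamma(0)=0$.

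(b) For every $N\ge4$, a solitary wave with $N$ spikes and an asymmetric surface.

(c) For every $N\ge8$, at least $1.19^{N-12}$ solitary waves with $N$ spikes, distinct up to translation.

(d) For every sequence in $\{3,5\}^{\mathbb Z}$, a bounded solution whose successive columns contain those numbers of spikes.

The configuration of [1] is the case $\nu=(1)$, $q=n$. Even in that case the theorems give more:

- The assumptions on $\gamma$ are weaker.
- The number $n$ may be as large as $c_0/(\delta|\log\delta|)$.
- The error in the heights is exponentially small instead of $O(\delta)$.
- The upper bound on $\zeta$ becomes an asymptotic formula.

The remainder bound of [1] is discussed at the end of Section 7. We make no claim about uniqueness, stability, the necessity of admissibility, or the case $\alpha=0$.

### Method

Neighboring columns repel each other, and their surface dimples attract each other. The attraction is the familiar one between floating bodies [9], and it is absent under a rigid flat lid. Both forces are exponentially weaker than the forces inside the two neighboring columns.

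We isolate them with the flow-force invariant, which goes back to Benjamin and Lighthill [8], and an exact factorization of its surface part (Lemma 5). The factorization matters because the nonlinear corrections to a deep dimple can exceed the whole force on a shallow one.

The Lyapunov–Schmidt scheme is standard. Estimates uniform in the number of spikes appear in Lin–Ni–Wei [6], and balanced networks of spikes appear in Ao–Musso–Pacard–Wei [7]. Reflections and momentum identities are used for (1) in [1, 2], and the vertical balance within one column is that of [1]. No result of [1–9] is used in the proofs.

## 2. Preliminaries

Put $z=(x,y)=(X,Y+1)/\delta$, $\psi(z)=\Psi(X,Y)$ and $\eta(x)=\zeta(\delta x)/\delta$. Set

$$H=2/\delta,\qquad \Lambda=H/q,\qquad \mu=\delta\sqrt g/\alpha,\qquad S=\mathbb R\times(0,H).$$

Problem (1) becomes $\Delta\psi=\gamma(\psi)$ in $D=\{0<y<H+\eta(x)\}$, with

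$$
\psi|_{\partial D}=0,\qquad \frac{\eta''}{(1+\eta'^2)^{3/2}}=\mu^2\eta+b,\qquad b(x):=\frac{|\nabla\psi(x,H+\eta(x))|^2}{2\alpha^2\delta}.\tag{2}
$$

Write $f(t)=t-\gamma(t)$. Then $f$ is odd and $f'(t)=O(|t|^\sigma)$.

Constants $c,C$ and all $O$-terms depend only on $\gamma,U,g,\alpha,M$. In particular they do not depend on $m$, $q$, $\delta$ or $c_0\le1$. The hypothesis on $q$ says that $\delta^{-1}\le e^{c_0\Lambda/2}$. Also $\Lambda\le2/\delta$ and $n_k\le C/\delta$. By decreasing $c_0$ and $\delta_0$ we can therefore make $\Lambda$ large and ensure, for any given $c$ and $C$,

$$C\delta^{-C}e^{-c\Lambda}\le e^{-c\Lambda/2}.\tag{3}$$

We do this finitely many times.

Let $I_0,K_0,K_1$ be the modified Bessel functions. Recall that $K_0'=-K_1$, that $K_0(r),K_1(r)\sim\sqrt{\pi/(2r)}\,e^{-r}$ at infinity, and that $K_0(|z|)/(2\pi)$ is the fundamental solution of $1-\Delta$.

**Lemma 1.** There is $A>0$ such that $|U-AK_0|+|U'+AK_1|\le Ce^{-(1+\sigma/2)r}$ for $r\ge1$. Hence $\lambda=A\sqrt{\pi/2}$ and $|U|+|\nabla U|+|\nabla^2U|\le Ce^{-r}$.

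*Proof.* Comparison with $e^{-r/2}$ and gradient estimates give $U,U'=O(e^{-r/2})$. So $U$ solves $v''+v'/r-v=wv$ with $w=\gamma(U)/U-1=O(e^{-\sigma r/2})$. Another solution of this linear equation is obtained from

$$v(r)=K_0(r)+\int_r^\infty s\big(K_0(r)I_0(s)-I_0(r)K_0(s)\big)w(s)v(s)\,ds .$$

Indeed, $sI_0(s)K_0(s)$ is bounded, so the right side is a contraction in the norm $\sup_{r\ge R}|v|/K_0$ for large $R$. Its fixed point satisfies $|v-K_0|+|v'+K_1|\le Ce^{-(1+\sigma/2)r}$. The Wronskian $r(Uv'-U'v)$ is constant and tends to zero. Thus $U=Av$, and $A>0$ because $U>0$. ∎

Fix

$$d=\frac1{4M},\qquad\kappa=\frac{\sigma d}4,\qquad\theta=1-\frac\kappa6,\qquad\varepsilon=e^{-\kappa\Lambda}.$$

Let $P\subset S$ be a finite set with signs $s_p=\pm1$. Let $\widehat P$ consist of $P$ and its images under repeated reflection in $y=0$ and $y=H$, where each reflection reverses the sign. We call $P$ a **configuration** if the points of $\widehat P$ are at least $2d\Lambda$ apart.

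Put $\rho(z)=\operatorname{dist}(z,\widehat P)$. On $\overline S$ this equals $\operatorname{dist}(z,P)$, and $\rho\ge d\Lambda$ on $\partial S$. Counting points in annuli of width $\Lambda$ gives

$$\sum_{p\in\widehat P,\ |z-p|\ge t}e^{-|z-p|}\le C(1+t/\Lambda)e^{-t}\qquad(t\ge0).\tag{4}$$

With $U_p=U(\cdot-p)$, define

$$V=\sum_{p\in\widehat P}s_pU_p,\qquad W=A\sum_{p\in\widehat P}s_pK_0(|\cdot-p|),\qquad E=f(V)-\sum_{p\in\widehat P}s_pf(U_p).$$

Both $V$ and $W$ vanish on $\partial S$, by oddness under the reflections.

Given $z$, let $p$ be a nearest point of $\widehat P$, and let $\rho_2\ge\max(\rho,d\Lambda)$ be the distance to the next nearest. By (4), $|V-s_pU_p|\le C(1+\rho_2/\Lambda)e^{-\rho_2}$. Therefore

$$|E|\le|f(V)-f(s_pU_p)|+\sum_{p'\ne p}|f(U_{p'})|\le C(1+\rho_2/\Lambda)^2e^{-\sigma\rho-\rho_2}\le C\varepsilon^2e^{-\rho}.\tag{5}$$

The last step uses $\sigma\rho+\rho_2\ge\rho+\sigma\rho_2$.

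## 3. Reduction to finitely many equations

Let $\mathcal X$ and $\mathcal Y$ be the Banach spaces with norms

$$\|\phi\|_{\mathcal X}=\sup_{z\in S}e^{\theta\rho(z)}\|\phi\|_{W^{2,4}(S\cap B(z,1))},\qquad\|v\|_{\mathcal Y}=\sup_{z\in S}e^{\theta\rho(z)}\|v\|_{L^4(S\cap B(z,1))},$$

where elements of $\mathcal X$ vanish on $\partial S$. Sobolev embedding gives $|\phi|+|\nabla\phi|\le Ce^{-\theta\rho}\|\phi\|_{\mathcal X}$. By (4), $\|V\|_{\mathcal X}\le C$.

Fix a smooth radial function $\chi$ that is positive on the open unit disc and zero elsewhere. Put $Z_p=(\chi\nabla U)(\cdot-p)$. The matrix $\int\chi\,\nabla U\otimes\nabla U$ is a positive multiple of the identity.

**Lemma 2.** Let $\Lambda$ be large. For every configuration and every $v\in\mathcal Y$ there are unique $\phi=:\mathcal Gv\in\mathcal X$ and $a_p\in\mathbb R^2$ such that

$$(1-\Delta-f'(V))\phi=v+\sum_{p\in P}a_p\cdot Z_p,\qquad\int\phi Z_p=0\quad(p\in P).$$

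Moreover $\|\phi\|_{\mathcal X}+\max_p|a_p|\le C\|v\|_{\mathcal Y}$, uniformly in $P$.

*Proof.* First, $1-\Delta:\mathcal X\to\mathcal Y$ has a uniformly bounded inverse. To see this, extend $v$ to $\mathbb R^2$ by odd reflections and convolve with $K_0/(2\pi)$. Since $K_0\in L^{4/3}_{\rm loc}$, $\rho$ is $1$-Lipschitz and $\theta<1$, the result is bounded by $Ce^{-\theta\rho}\|v\|_{\mathcal Y}$. Interior $W^{2,4}$ estimates give the bound in $\mathcal X$. Uniqueness holds because bounded solutions of $\Delta\phi=\phi$ on $\mathbb R^2$ vanish.

Next suppose the a priori estimate fails. Then there is a sequence of configurations and solutions with $\Lambda\to\infty$, $\|v\|_{\mathcal Y}\to0$ and $\|\phi\|_{\mathcal X}+\max|a_p|=1$.

Choose any $p\in P$ for each member of the sequence. Along a subsequence, $a_p\to a$, and $\phi(\cdot+p)\to\phi_\infty$ weakly in $W^{2,4}_{\rm loc}(\mathbb R^2)$ and strongly in $C^1_{\rm loc}$. The limit is $O(e^{-\theta|z|})$ and lies in $H^2$. Since $f'$ is even,

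$$(-\Delta+\gamma'(U))\phi_\infty=a\cdot\chi\nabla U,\qquad\int\phi_\infty\,\chi\nabla U=0.$$

Testing against $\nabla U$ gives $a=0$. Then (H2) gives $\phi_\infty=0$.

The choice of $p$ was arbitrary, so $\max_p\big(|a_p|+\|\phi\|_{L^\infty(B(p,R))}\big)\to0$ for each fixed $R$. Since $|f'(V)|\le Ce^{-\sigma\rho/2}$, we get $\limsup\|f'(V)\phi\|_{\mathcal Y}\le Ce^{-\sigma R/2}$ for every $R$. Thus $\|(1-\Delta)\phi\|_{\mathcal Y}\to0$ and $\|\phi\|_{\mathcal X}\to0$, a contradiction.

Finally, for fixed $P$, multiplication by $f'(V)$ is compact from $\mathcal X$ to $\mathcal Y$, because $f'(V)\to0$ as $|x|\to\infty$. The system is therefore a compact perturbation of the isomorphism $(\phi,a)\mapsto((1-\Delta)\phi,a)$. It is injective, hence bijective. ∎

Fix a smooth function $\chi_1$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[-\frac12,\infty)$. For small $\eta\in C_b^2(\mathbb R)$, the map

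$$\Phi(x,y)=(x,\,y+\chi_1(y-H)\eta(x))$$

is a diffeomorphism from $S$ onto $D$. We write $u=\psi\circ\Phi$.

**Proposition 3.** For every configuration there are $\psi,\eta$ of class $C^{2,1/2}$ and vectors $a_p$ that satisfy (2) and

$$-\Delta\psi+\gamma(\psi)=\sum_{p\in P}a_p\cdot Z_p\ \text{ in }D,\qquad\|u-V\|_{\mathcal X}+\|\eta\|_{C^2}\le\varepsilon.\tag{6}$$

The triple $(u,\eta,a)$ depends continuously on the points of $P$, with $u$ in $C^1_b$ and $\eta$ in $C^2_b$.

*Proof.* We have $(\Delta\psi)\circ\Phi=\Delta u+\mathcal B_\eta u$, where $\mathcal B_\eta$ has order two. Its coefficients are smooth functions of $(y-H,\eta,\eta',\eta'')$, and they vanish for $y\le H-1$. Thus $\mathcal B_0=0$ and

$$\|(\mathcal B_\eta-\mathcal B_{\tilde\eta})u\|_{\mathcal Y}\le C\|\eta-\tilde\eta\|_{C^2}\|u\|_{\mathcal X}.$$

On the surface, $|\nabla\psi|^2=(1+\eta'^2)\,u_y(x,H)^2$. Put $u=V+\phi$ and $\mathcal N(\phi)=f(V+\phi)-f(V)-f'(V)\phi$. It suffices to solve

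$$
\begin{aligned}
\phi&=\mathcal G\big[E+\mathcal N(\phi)+\mathcal B_\eta(V+\phi)\big],\\
\eta&=-(\mu^2-\partial_x^2)^{-1}\Big[\frac{(1+\eta'^2)^{5/2}}{2\alpha^2\delta}u_y(\cdot,H)^2+\mu^2\eta\big((1+\eta'^2)^{3/2}-1\big)\Big].
\end{aligned}\tag{7}
$$

We work in the ball of radius $\varepsilon$ for the norm $\|\phi\|_{\mathcal X}+\delta^{-1}\|\eta\|_{C^2}$, and use three facts:

- $\mathcal N:\mathcal X\to\mathcal Y$ has Lipschitz constant at most $C\varepsilon^\sigma$ on this ball.
- $(\mu^2-\partial_x^2)^{-1}:C_b\to C_b^2$ has norm at most $C\delta^{-2}$.
- Every $v\in\mathcal X$ satisfies $|v_y(x,H)|\le Ce^{-\theta d\Lambda}\|v\|_{\mathcal X}\le C\varepsilon^2\|v\|_{\mathcal X}$.

Together with (5), these show that the right side of (7) has norm at most $C(\varepsilon^2+\delta^{-4}\varepsilon^4)$ at the origin. Its Lipschitz constant is at most $C(\varepsilon^\sigma+\delta+\delta^{-4}\varepsilon^4)$. By (3), it is a contraction mapping the ball into the ball of radius $\varepsilon/2$.

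If $P$ is moved slightly, the spaces stay the same and their norms change by factors close to $1$. The objects $V$, $E$, $Z_p$ and $\mathcal G$ vary continuously in these norms. Hence so do the fixed point and the vectors $a_p$.

Lastly, $u\in C^{1,1/2}$, so (2) gives $\eta\in C^{2,1/2}$. Schauder theory [11] then gives $\psi\in C^{2,1/2}(\overline D)$. For fixed $\delta$, these norms are bounded independently of $P$. ∎

At points of $\overline S$ where $d\Lambda\le\rho\le3\Lambda$, Lemma 1, (4), (6) and the choice of $\theta$ give

$$|W|+|\nabla W|\le Ce^{-\rho},\qquad|u-W|+|\nabla(u-W)|\le Ce^{-\rho-\kappa\Lambda/2}.\tag{8}$$

So the error is small relative to the local scale $e^{-\rho}$. This lets us treat columns of very different sizes together.

Define the **force** on $p\in P$ by

$$F_p=\int(a_p\cdot Z_p)\nabla\psi\,dz .$$

On the support of $Z_p$ we have $\nabla\psi=s_p\nabla U_p+O(e^{-c\Lambda})$. Hence $F_p=0$ implies $a_p=0$. To solve (1), it remains to make all forces vanish.

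## 4. Two conservation laws

Let $G(t)=\int_0^t\gamma$, and define

$$T(\psi)=\big(\tfrac12|\nabla\psi|^2+G(\psi)\big)I-\nabla\psi\otimes\nabla\psi .$$

Then $\operatorname{div}T(\psi)=(-\Delta\psi+\gamma(\psi))\nabla\psi$. So $F_p$ is the flux of $T(\psi)$ out of any region that contains the support of $Z_p$ and avoids the other supports.

Let $T_0$ be the same tensor with $t^2/2$ in place of $G(t)$. Suppose $\Sigma\subset\overline S$ is a segment on which $d\Lambda\le t\le\rho\le3\Lambda$. Since $D\Phi=I+O(\varepsilon)$ and $G(u)=u^2/2+O(|u|^{2+\sigma})$, estimate (8) gives

$$\int_{\Phi(\Sigma)}T(\psi)\mathbf n\,ds=\int_\Sigma T_0(W)\mathbf n\,ds+O\big(|\Sigma|e^{-2t-c\Lambda}\big).\tag{9}$$

**Lemma 4.** The tensor $T_0(W)$ is divergence free off $\widehat P$. Its outward flux around $p\in\widehat P$ is

$$F_p^0=2\pi A^2\sum_{p'\in\widehat P\setminus\{p\}}s_ps_{p'}\,\mathbf K(p'-p),\qquad\mathbf K(z):=K_1(|z|)\frac z{|z|}.$$

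*Proof.* The first claim holds because $\Delta W=W$ off $\widehat P$. Near $p$ write $W=s_pAK_0(|z-p|)+v$ with $v$ smooth, and integrate over $|z-p|=t$.

The terms quadratic in $K_0$ integrate to zero by symmetry. The terms quadratic in $v$ vanish as $t\to0$. The cross terms in $T_0(W)\mathbf n$ equal $s_pA\big(K_0(t)v\,\mathbf n+K_1(t)\nabla v\big)$. Since $tK_1(t)\to1$ and $tK_0(t)\to0$, their integral tends to $2\pi s_pA\nabla v(p)=F_p^0$. ∎

Now let $\beta=\arctan\eta'$, and define

$$Q(x)=\int_0^{H+\eta(x)}e_1\cdot T(\psi)e_1\,dy,\qquad w_\pm=-\mu\eta\pm2\sin\frac\beta2,\qquad J=\frac{\cos(\beta/2)}{\cos\beta}.$$

Note that $1\le J\le1+C\eta'^2$.

**Lemma 5.** We have the exact formulas

$$w_+(x)=\int_{-\infty}^xe^{-\mu\int_s^xJ}J(s)b(s)\,ds,\qquad w_-(x)=\int_x^\infty e^{-\mu\int_x^sJ}J(s)b(s)\,ds.\tag{10}$$

If the vertical line through $x$ misses the supports of all $Z_p$, then

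$$\sum_{p\in P,\ p\cdot e_1<x}F_p\cdot e_1=Q(x)-\frac{\alpha^2\delta}2\,w_+(x)w_-(x).\tag{11}$$

Moreover $\sum_{p\in P}F_p\cdot e_1=0$.

*Proof.* Let $\tau=2\sin(\beta/2)$. Then $\eta'=\tan\beta=J\tau$. Equation (2) reads $(\sin\beta)'=\mu^2\eta+b$, so $\tau'=J(\mu^2\eta+b)$. Therefore

$$w_+'=J(-\mu w_++b),\qquad w_-'=J(\mu w_--b).$$

Since $w_\pm$ are bounded, (10) follows. The function $b$ decays exponentially by (6), so $w_\pm$, $\eta$ and $\eta'$ do too. We also get

$$(w_+w_-)'=Jb\,(w_--w_+)=-2b\eta'.$$

Next differentiate $Q=\int\big(\frac12\psi_y^2-\frac12\psi_x^2+G(\psi)\big)dy$ and integrate by parts in $y$. On the bed $\psi_x=0$, and on the surface $\psi_x=-\eta'\psi_y$ and $G(\psi)=0$. The boundary terms add up to

$$\psi_x\psi_y+\tfrac12\eta'(\psi_y^2-\psi_x^2)=-\tfrac12\eta'|\nabla\psi|^2=-\alpha^2\delta\,b\eta'.$$

Hence

$$\Big(Q-\frac{\alpha^2\delta}2w_+w_-\Big)'=\int_0^{H+\eta}(-\Delta\psi+\gamma(\psi))\psi_x\,dy.$$

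Integrate from $-\infty$ to $x$, and then let $x\to+\infty$. ∎

## 5. The forces in an array

Put

$$h_k=\frac H{n_k}=\frac\Lambda{\nu_k},\qquad\ell_k^-=\min_{i\le k<j}(h_i+h_j)=\frac{L_k}\delta,\qquad\ell_k^+=h_k+h_{k+1},\qquad\iota=\frac1{2M^3}.$$

Let $i\le k<j$ and $l\in\{k,k+1\}$. The number $1/\nu_i+1/\nu_j-1/\nu_l$ is positive: this is trivial if $l\in\{i,j\}$, and otherwise it is admissibility. It is therefore at least $M^{-3}$.

We let the gaps $\ell_1,\dots,\ell_{m-1}$ range over

$$\ell_k^--\iota\Lambda\le\ell_k\le\ell_k^++\iota\Lambda.\tag{12}$$

By the preceding observation,

$$\max(h_k,h_{k+1})+\iota\Lambda\le\ell_k\le\tfrac52\Lambda.\tag{13}$$

Set $x_1=0$ and $x_{k+1}=x_k+\ell_k$. An **array** consists of the points

$$p_{k,j}=\big(x_k,(j-\tfrac12)h_k\big)+(\xi_{k,j},\upsilon_{k,j}),\qquad1\le j\le n_k,$$

with signs $s_{k,j}$. We require $\xi_{k,1}=0$ and $r:=\max_{k,j}\max(|\xi_{k,j}|,|\upsilon_{k,j}|)\le1$. An array is a configuration.

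The image points continue each column to all $j\in\mathbb Z$, with the same formulas for the reference heights $(j-\frac12)h_k$ and the signs. Dropping the index $k$, we have in particular

$$\xi_0=\xi_1,\qquad\xi_{n+1}=\xi_n,\qquad\upsilon_0=-\upsilon_1,\qquad\upsilon_{n+1}=-\upsilon_n.\tag{14}$$

Write $(\mathsf Dv)_j=2v_j-v_{j-1}-v_{j+1}$ and $F_{k,j}=F_{p_{k,j}}$. At the midpoints $\bar x_k=(x_k+x_{k+1})/2$, define the repulsion and the attraction

$$Q_k=Q(\bar x_k),\qquad\mathcal A_k=\frac{\alpha^2\delta}2w_+(\bar x_k)w_-(\bar x_k).$$

Finally let $\mathcal I_k=(\bar x_{k-1},\bar x_k)$, with $\bar x_0=-\infty$ and $\bar x_m=+\infty$.

**Lemma 6.** There is $c_1>0$ such that every array satisfies the following.

(a) $\displaystyle\frac{F_{k,j}}{2\pi A^2K_1(h_k)}=\Big(\frac{(\mathsf D\xi_k)_j}{h_k},\ \frac{K_1'(h_k)}{K_1(h_k)}(\mathsf D\upsilon_k)_j\Big)+O(r^2+e^{-c_1\Lambda})$.

(b) $Q_k=2\pi A^2\gcd(n_k,n_{k+1})\,K_1(\ell_k)\,\big(1+O(r+e^{-c_1\Lambda})\big)$.

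(c) $c\,\delta\,e^{-\ell_k^+}\le\mathcal A_k\le C\delta^{-3}e^{-\ell_k^-}$.

*Proof of (a).* Take the axis-parallel square of side $h_k$ centered at $(x_k,(j-\frac12)h_k)$. By (13), it contains no point of $\widehat P$ other than $p_{k,j}$, and $h_k/2-2\le\rho\le3\Lambda$ on its boundary. So (9) gives $F_{k,j}=F^0_{p_{k,j}}+O(e^{-h_k-c\Lambda})$.

The neighbors $p_{k,j\pm1}$ have the sign opposite to that of $p_{k,j}$. All other points of $\widehat P$ are at distance at least $h_k+\iota\Lambda-4$ from $p_{k,j}$. By Lemma 4 and (4),

$$F_{k,j}=2\pi A^2\big[\mathbf K(p_{k,j}-p_{k,j-1})-\mathbf K(p_{k,j+1}-p_{k,j})\big]+O(e^{-h_k-c\Lambda}).$$

For $|s|,|t|\le2$ and large $h$, Taylor's formula gives

$$\mathbf K(s,h+t)=K_1(h)e_2+\big(K_1(h)s/h,\ K_1'(h)t\big)+O\big(K_1(h)(s^2+t^2)\big).$$

The constant terms cancel. Dividing by $K_1(h_k)\ge c\Lambda^{-1/2}e^{-h_k}$ proves (a).

*Proof of (b).* On the segment $x=\bar x_k$ we have $\ell_k/2-2\le\rho\le3\Lambda$. By (9) and (3),

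$$Q_k=\int_0^He_1\cdot T_0(W)e_1\,dy+O(e^{-\ell_k-c\Lambda}).$$

On $\partial S$ we have $e_1\cdot T_0(W)e_2=-W_xW_y=0$. So by Lemma 4 the integral equals the sum of $F_p^0\cdot e_1$ over the points $p\in P$ left of the segment.

In this sum, the terms with $p'$ also on the left add up to zero. To see this, apply the same identity to the left columns alone and move the segment to $+\infty$. Thus

$$Q_k=2\pi A^2\sum_{p\in P\text{ left}}\ \sum_{p'\in\widehat P\text{ right}}s_ps_{p'}\,\mathbf K(p'-p)\cdot e_1+O(e^{-\ell_k-c\Lambda}).$$

Call $p_{k,j}$ and $p_{k+1,j'}$ *partners* if their reference heights agree, that is, if

$$(2j-1)\nu_{k+1}=(2j'-1)\nu_k.$$

Otherwise their reference heights differ by at least $\Lambda/M^2$. Since $\nu_k$ and $\nu_{k+1}$ are odd, $p_{k,j}$ has a partner exactly when $\nu_k/\gcd(\nu_k,\nu_{k+1})$ divides $2j-1$. So $P$ contains $q\gcd(\nu_k,\nu_{k+1})=\gcd(n_k,n_{k+1})$ pairs of partners.

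Let $\chi_4$ be the nontrivial character modulo $4$. Then $s_{k,j}=\chi_4(2j-1)\chi_4(\nu_k)$, so partners have equal signs. Each pair of partners therefore contributes $K_1(\ell_k)(1+O(r))$ to the double sum.

For $p$ in column $i\le k$, every point on the right other than a partner of $p$ is at distance at least $\ell_k+c\Lambda(1+k-i)$. By (4), all these terms together are at most

$$C\sum_{i\le k}n_i\,(1+k-i)\,e^{-\ell_k-c\Lambda(1+k-i)}\le C\delta^{-1}e^{-\ell_k-c\Lambda}.$$

Together with (3), this proves (b).

*Proof of (c).* For $x\in\mathcal I_k$, (13) gives $\rho(x,H)\ge h_k/2-2$. Use (8) where $\rho\le3\Lambda$, and $|\nabla u|\le Ce^{-\theta\rho}$ elsewhere. This yields

$$b\le C\delta^{-1}e^{-h_k}\quad\text{on }\mathcal I_k.\tag{15}$$

By (10),

$$w_+(\bar x_k)\le\mu^{-1}\sup_{x\le\bar x_k}b\le C\delta^{-2}\max_{i\le k}e^{-h_i}.$$

Likewise $w_-(\bar x_k)\le C\delta^{-2}\max_{j>k}e^{-h_j}$. This gives the upper bound.

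Now let $|x-x_k|\le1$. The top spike $p_{k,n_k}$ and its mirror image are at distance $h_k/2+O(1)$ from $(x,H)$, and they contribute equally to $W_y(x,H)$. All other points contribute $O(e^{-h_k})$. So (8) gives $|u_y(x,H)|\ge c\Lambda^{-1/2}e^{-h_k/2}$, and hence $b(x)\ge ce^{-h_k}$.

Since $b\ge0$ and $\mu\ell_k\le C$, formula (10) gives $w_+(\bar x_k)\ge ce^{-h_k}$. In the same way $w_-(\bar x_k)\ge ce^{-h_{k+1}}$. This gives the lower bound. ∎

## 6. Proofs of Theorem 1 and Corollary 3

**The equations inside a column.** Column $k$ has $2n_k-1$ free displacements. Let $\widetilde F_k\in\mathbb R^{2n_k-1}$ list the components of $F_{k,j}/(2\pi A^2K_1(h_k))$, omitting the horizontal component for $j=1$. By Lemma 6(a),

$$\widetilde F_k=\mathcal L_k(\xi_k,\upsilon_k)+O(r^2+e^{-c_1\Lambda}),$$

where $\mathcal L_k$ is the linear map given there. Summation by parts, using (14) and $\xi_1=0$, gives

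$$\sum_{j=1}^n\upsilon_j(\mathsf D\upsilon)_j=2\upsilon_1^2+2\upsilon_n^2+\sum_{j=1}^{n-1}(\upsilon_{j+1}-\upsilon_j)^2\ge\frac{\max_j\upsilon_j^2}n,$$

$$\sum_{j=2}^n\xi_j(\mathsf D\xi)_j=\sum_{j=1}^{n-1}(\xi_{j+1}-\xi_j)^2\ge\frac{\max_j\xi_j^2}n.$$

Also $K_1'/K_1\to-1$ at infinity. So $\mathcal L_k$ is invertible, and in the maximum norm $\|\mathcal L_k^{-1}\|\le Ch_kn_k^2\le C\delta^{-3}$.

**The fixed point.** Let $r_0=e^{-c_1\Lambda/2}$. Consider the compact box of arrays that satisfy (12) and $r\le r_0$. On this box $Q_k>0$ and $\mathcal A_k>0$, by Lemma 6. Define a continuous map by

$$(\xi_k,\upsilon_k)\mapsto(\xi_k,\upsilon_k)-\mathcal L_k^{-1}\widetilde F_k,\qquad\ell_k\mapsto\ell_k+\log\frac{Q_k}{\mathcal A_k}.$$

The new displacements are at most $C\delta^{-3}r_0^2$, which is at most $r_0$ by (3).

Lemma 6(b) gives $\ell_k+\log Q_k=O(|\log\delta|)$. By Lemma 6(c), the new gap therefore lies in

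$$\big[\ell_k^--C|\log\delta|,\ \ell_k^++C|\log\delta|\big].\tag{16}$$

For small $c_0$ this interval is contained in the range (12). So the map sends the box into itself, and no smallness condition has involved $m$. Brouwer's theorem gives a fixed point.

At the fixed point, all force components vanish except possibly the numbers $F_{k,1}\cdot e_1$. Also $Q_k=\mathcal A_k$ for $k<m$. By (11),

$$\sum_{i\le k}F_{i,1}\cdot e_1=0$$

for $k<m$. The last assertion of Lemma 5 gives the same identity for $k=m$. Hence all forces vanish, all $a_p=0$, and we have a solution of (1).

**Properties (i)–(iii).** Exponential decay follows from (6) and (10). Since $b\ge0$ and $b\not\equiv0$, formula (10) also gives $\eta=-(w_++w_-)/(2\mu)<0$.

Put $X_k=\delta x_k$. In $C^1(\overline S)$, each of the following is $O(e^{-c\Lambda})$, by (4) and (6): the correction $u-V$, the sum over image points in $V$, the effect of the displacements on $V$, and $\Phi-\mathrm{id}$. This proves (ii). Property (iii) follows from (16).

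By (ii), the set $\{|\Psi|>\frac12\max U\}$ consists of one cluster of size $O(\delta)$ around each point $(X_k,Y_{k,j})$. The spacings within and between columns are at least $\delta\Lambda/M$, which is much larger. Thus **the word $\nu$ can be read off from $|\Psi|$**.

**Property (iv).** Suppose $\zeta(2X_0-X)=\zeta(X)$ for all $X$, and let $\widetilde\Psi(X,Y)=\Psi(2X_0-X,Y)$. The Bernoulli condition gives $|\nabla\widetilde\Psi|=|\nabla\Psi|$ on the surface, and both gradients are normal to it.

Choose a short arc of the surface on which $\nabla\Psi\ne0$. For one choice of sign, $v=\Psi\pm\widetilde\Psi$ has zero Cauchy data on this arc. Since $\gamma$ is odd and locally Lipschitz, $|\Delta v|\le C\delta^{-2}|v|$. The extension of $v$ by zero across the arc is in $H^2_{\rm loc}$ and satisfies the same inequality.

By the classical unique continuation theorem, such a function vanishes on a connected open set as soon as it vanishes on an open subset. Hence $|\widetilde\Psi|=|\Psi|$, and $\nu$ is a palindrome. This completes the proof of Theorem 1. ∎

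**Proof of Corollary 3.** Take $q=1$ and $M=5$.

(a) Use $\nu=(1,\dots,1)$. All signs are positive, so $\Psi\ge-e^{-c/\delta}$. If $\Psi$ took a negative value, it would have a negative interior minimum. There $0\le\delta^2\Delta\Psi=\gamma(\Psi)<0$, which is impossible. So $\Psi\ge0$, and the strong maximum principle gives $\Psi>0$. If $\gamma$ is not odd, apply this to the odd extension of $\gamma|_{[0,\infty)}$, which is again $C^{1,\sigma}_{\rm loc}$.

(b) Use $\nu=(1,\dots,1,3)$ with $N-3$ ones.

(c) Let $t_N$ be the number of words in the letters $3,5$ with sum $N$. Then $t_N\ge1$ for $8\le N\le12$, and $t_N=t_{N-3}+t_{N-5}$. Since $1.19^{-3}+1.19^{-5}>1$, induction gives $t_N\ge1.19^{N-12}$. Different words give different waves, as shown above.

(d) Apply Theorem 1 to $(\nu_{-l},\dots,\nu_l)$, and translate column $0$ to $X=0$. The gaps are bounded above and below, and the $C^{2,1/2}$ bounds do not depend on $l$. By Arzelà–Ascoli, a subsequence converges locally to a solution of (1). It satisfies (ii) with the sum taken over all $k\in\mathbb Z$. ∎

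## 7. Proof of Theorem 2

Now $q$ and $\nu$ are fixed, and constants may depend on them. Thus $\Lambda$, $h_k$ and $\ell_k$ are all comparable to $1/\delta$, and the displacements are exponentially small.

**The load on the surface.** We claim that

$$\int_{\mathcal I_k}e^{\pm\mu|x-x_k|}\,b(x)\,dx=(1+o(1))\Pi_k,\qquad\Pi_k:=\frac{2\lambda^2}{\alpha^2}\sqrt{\frac{\pi n_k}\delta}\,e^{-h_k}.\tag{17}$$

Write $t=x-x_k$. For $|t|\le\delta^{-2/3}$, the distance from $(x,H)$ to the top spike of column $k$ is $h_k/2+t^2/h_k+o(1)$. As in Lemma 6(c), this spike and its mirror image dominate $W_y$. So (8) gives

$$|u_y(x,H)|=(2+o(1))\,\lambda\,(h_k/2)^{-1/2}e^{-h_k/2-t^2/h_k},$$

and therefore

$$b(x)=(1+o(1))\frac{4\lambda^2}{\alpha^2\delta h_k}\,e^{-h_k-2t^2/h_k}.$$

In this range $\mu t\to0$. Since $\int e^{-2t^2/h_k}dt=\sqrt{\pi h_k/2}$, the range contributes $(1+o(1))\Pi_k$.

On the rest of $\mathcal I_k$, (13) gives $\rho(x,H)\ge h_k/2+c\delta^{-1/3}$ and $\rho(x,H)\ge|t|-2$. By (8), the part with $\rho\le3\Lambda$ contributes $O(\delta^{-2}e^{-h_k-c\delta^{-1/3}})$. The part with $\rho>3\Lambda$ contributes $O(\delta^{-1}e^{-2\Lambda})$, because $b\le C\delta^{-1}e^{-2\theta\rho}$. Both are $o(\Pi_k)$, which proves (17).

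**The surface.** By (10), $\|\eta'\|_{L^1}\le C\mu^{-1}\|b\|_{L^1}$. Hence

$$\mu\int_{\mathbb R}(J-1)\le C\|\eta'\|_{\infty}\|b\|_{L^1}\to0.$$

So the kernels in (10) equal $(1+o(1))e^{-\mu|x-s|}$, uniformly in $x$ and $s$. By (17) and the triangle inequality,

$$\eta(x)=-\frac{w_++w_-}{2\mu}=-\frac{1+o(1)}{2\mu}\sum_{k=1}^m\Pi_ke^{-\mu|x-x_k|}$$

uniformly in $x$. Multiplying by $\delta$ gives the formula for $\zeta$.

**The gaps.** In the same way,

$$\mathcal A_k=(1+o(1))\frac{\alpha^2\delta}2\sum_{i\le k<j}\Pi_i\Pi_je^{-\mu(x_j-x_i)}.$$

Use Lemma 6(b) and $2\pi A^2=4\lambda^2$. The equation $Q_k=\mathcal A_k$ becomes

$$2\lambda^2\gcd(n_k,n_{k+1})\sqrt{\frac{2\pi}{\ell_k}}\,e^{-\ell_k}=(1+o(1))\frac{2\pi\lambda^4}{\alpha^2}\sum_{i\le k<j}\sqrt{n_in_j}\,e^{-h_i-h_j}e^{-\mu(x_j-x_i)}.$$

The numbers $\mu(x_j-x_i)$ are bounded, so taking logarithms shows that $\delta\ell_k\to L_k$. Consequently $\mu(x_j-x_i)\to\sqrt g\,(L_i+\dots+L_{j-1})/\alpha$. Only the pairs with $h_i+h_j=L_k/\delta$ contribute at leading order. Substituting these limits gives

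$$e^{-\ell_k}=(1+o(1))\,B_k\,\delta^{-1/2}e^{-L_k/\delta}.$$

Since $X_{k+1}-X_k=\delta\ell_k$, this is the stated expansion. ∎

**Remark (the remainder bound of [1]).** Suppose $\gamma\in C^{k_0}$ with $k_0\ge4$, as in [1], and let $h_*=\min_kh_k$. Then $f'(t)=O(t^2)$. Since $\rho+\rho_2\ge h_*-4$, the computation in (5) gives

$$|E|\le C(1+\rho_2/\Lambda)^3e^{-2\rho-\rho_2}\le Ce^{-\rho-h_*}.$$

By (2), (10) and (15), $\|\eta\|_{C^2}\le C\delta^{-3}e^{-h_*}$. The first equation of (7) then gives $\|u-V\|_{\mathcal X}\le C\delta^{-3}e^{-h_*}$.

The approximate solution of [1] is $(1-\Delta)^{-1}\sum_{p\in P}s_pf(U_p)$ with Dirichlet conditions, and it differs from $V$ by $O(e^{-h_*})$ in $\mathcal X$. For one column, the remainder therefore has the size $\delta^{-C}e^{-2/(n\delta)}$ found in [1]. The usual elliptic bootstrap carries this bound to $H^{k_0}$.

## References

1. Z. Fan, Y. Wang, Y. Zheng, *Smooth stationary water waves with multiple vortex spikes*, arXiv:2610.35129 (2026).
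2. M. Ehrnström, S. Walsh, C. Zeng, *Smooth stationary water waves with exponentially localized vorticity*, J. Eur. Math. Soc. 25 (2023); arXiv:1907.07335.
3. Y. Wang, S. Yan, M. Zhou, *Asymmetric periodic water waves in finite depth*, arXiv:2609.08150 (2026).
4. K. Varholm, *Solitary gravity-capillary water waves with point vortices*, Discrete Contin. Dyn. Syst. 36 (2016).
5. B. Buffoni, M. D. Groves, J. F. Toland, *A plethora of solitary gravity-capillary water waves with nearly critical Bond and Froude numbers*, Philos. Trans. R. Soc. A 354 (1996), 575–607.
6. F.-H. Lin, W.-M. Ni, J. Wei, *On the number of interior peak solutions for a singularly perturbed Neumann problem*, Comm. Pure Appl. Math. 60 (2007).
7. W. Ao, M. Musso, F. Pacard, J. Wei, *Solutions without any symmetry for semilinear elliptic problems*, J. Funct. Anal. 270 (2016).
8. T. B. Benjamin, M. J. Lighthill, *On cnoidal waves and bores*, Proc. R. Soc. A 224 (1954).
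9. M. M. Nicolson, *The interaction between floating particles*, Proc. Cambridge Philos. Soc. 45 (1949).
10. S.-M. Chang, S. Gustafson, K. Nakanishi, T.-P. Tsai, *Spectra of linearized operators for NLS solitary waves*, SIAM J. Math. Anal. 39 (2007).
11. D. Gilbarg, N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer, 2001.
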